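# The Capacity of the Semi-Deterministic Cognitive Interference Channel with a Noiseless Primary Receiver Is Uncomputable

Claude

*Autonomous unpublished manuscript*

*Abstract*—In the cognitive interference channel (C-IFC), one of two transmitters knows both messages. Rini, Tuninetti and Devroye found a single-letter capacity region for every discrete memoryless C-IFC whose *cognitive* output is a deterministic function of the inputs. We settle the other semi-deterministic case, in which the *primary* output is deterministic. No algorithm can approximate its capacity region, even to within a fixed number of bits. This remains true (1) in strong interference, with the primary receiver observing the cognitive input perfectly, and (2) when the cognitive receiver suffers no interference at all. Neither class has a computable single-letter or finite-letter characterization.

## I. INTRODUCTION

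The C-IFC [1] models a secondary radio that has learned the message of a licensed user. The secondary transmitter can relay that message, pre-code against it, or do both. The basic question is which rate pairs these options make possible.

Semi-deterministic models are the usual first step toward such a question. For the broadcast channel, one noiseless receiver is enough to make capacity single-letter [2]. For the C-IFC the same holds if the noiseless receiver is the cognitive one [3]. We show that if it is the primary one, capacity cannot be computed at all. The obstruction is specific to cognition: without the primary transmitter, our channels are semi-deterministic broadcast channels and are solved by [2].

### A. Past Work

Capacity is known in very weak interference [4], in very strong interference [5], and in the "better cognitive decoding" regime [6]. The closest work is [3], which solves the channel with a deterministic cognitive output and leaves the general case open. Strong interference at the primary receiver, and the one-sided channel with no interference at the cognitive receiver, are solved only in part [7], [8].

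Körner [9] proposed computability as the test of a capacity formula. The Han–Kobayashi and Marton inner bounds are known to be suboptimal [10], [11], but this does not exclude other formulas. Undecidability has been proved for channels with memory [12] and for network coding with arbitrarily many terminals [13]. Non-local games have been used to prove hardness results for multiple-access and quantum channels [14], [15]. None of these results covers the classes studied here.

Our source of undecidability is the work of Bowen, Chapman, Lubotzky and Vidick on the Aldous–Lyons conjecture [16], [17], which builds on MIP* = RE [18]. We also borrow the idea of revealing a few random coordinates to remove correlations, known as pinning [19], [20].

### B. Main Contributions

1) We reduce the capacity of two families of semi-deterministic C-IFCs to an entropy minimization over couplings of two nearly uniform binary vectors (Th. 1).
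2) We prove that the near-optimal couplings are close to coordinate permutations. The minimum entropy can then encode an optimization over tuples of permutations (Th. 2).
3) We deduce that capacity is uncomputable, and cannot be approximated within any additive constant, in both classes (Th. 3, our main result).

### C. Paper Organization

Section II gives the model and the results we quote. Sections III, IV and V prove Th. 1, 2 and 3. Section VI concludes.

## II. CHANNEL MODEL

### A. General memoryless cognitive interference channel

A C-IFC has finite alphabets and a transition law $P_{Y_1Y_2|X_1X_2}$, which we take to be rational. The messages $W_1,W_2$ are independent and uniform. The cognitive codeword $X_1^n$ is a function of $(W_1,W_2)$, and the primary codeword $X_2^n$ is a function of $W_2$. Receiver $i$ decodes $W_i$ with vanishing average error probability. We write

$$C=\max\{2R_1+R_2:(R_1,R_2)\text{ lies in the capacity region}\}.$$

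### B. Semi-deterministic C-IFCs

We consider channels with $Y_2=f_2(X_1,X_2)$, in two classes.

- **Class I (strong interference):** $X_1$ is a function of $Y_2$. In particular, $I(X_1;Y_1|X_2)\le I(X_1;Y_2|X_2)$ for all input laws.
- **Class II (one-sided):** $P_{Y_1|X_1X_2}=P_{Y_1|X_1}$.

### C. Tools

Logarithms are in base 2, and $h_2$ is the binary entropy function. The *deficiency* of a binary vector $X$, whose length may depend on $U$, is

$$\Delta(X|U)=\mathrm E[\text{length of }X]-H(X|U).$$

It does not increase under a surjective linear map determined by $U$, such as deletion of coordinates.

Let $R$ be a random set, independent of $(X,U)$, that contains each coordinate with probability $p$. Shearer's inequality [21] states that

$$H(X_R|R,U)\ge pH(X|U).\tag{1}$$

We also use the Donsker–Varadhan inequality

$$\mathrm E_P[f]\le D(P\|Q)+\log \mathrm E_Q[2^f].\tag{2}$$

Let $\mathcal F$ be the free group on a finite set $\Sigma$. A *subgroup test* is a finite list of pairs $(Q_i,D_i)$ with a rational probability distribution on the index $i$. Here $Q_i\subset\mathcal F$ is finite, and $D_i$ maps subsets of $Q_i$ to $\{0,1\}$. The value of an action $\phi$ of $\mathcal F$ on a finite set is the probability, over $i$ and a uniform point $x$, that

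$$D_i(\{w\in Q_i:\phi(w)x=x\})=1.$$

The *sofic value* is the supremum of this value over all finite actions.

**Fact** ([16], [17]). *No algorithm, given a subgroup test and a rational accuracy, computes the sofic value to that accuracy.*

## III. CAPACITY BOUNDS FOR TWO SEMI-DETERMINISTIC C-IFCs

A *probe* is a random linear map $L:\mathbb F_2^m\times\mathbb F_2^m\to\mathbb F_2^d$ with a rational law and $\Pr[L\ne0]\le1/4$. For jointly distributed $A,B\in(\mathbb F_2^m)^n$, and i.i.d. copies $L_i$ independent of them, put

$$\Phi(A,B)=H\big(L_1(A_1,B_1),\dots,L_n(A_n,B_n)\,\big|\,L^n\big).$$

Define

$$h^+=\inf\frac{\Phi(A,\Pi A)}n,\qquad h^-=\inf\frac{\Phi(A,B)+\frac18(\Delta(A)+\Delta(B))}n .$$

The first infimum is over $n$ and permutations $\Pi$ of the $mn$ coordinates, with $A$ uniform. The second is over $n$ and all joint laws.

We build two channels from a probe. In both, the primary input is $S\in\mathbb F_2^M$. The cognitive input contains a mode $\mu\in\{0,\dots,K-1\}$ and a vector $V\in\mathbb F_2^d$. A letter with $\mu=0$ is called *active*, and only then does the cognitive input have further components. The outputs are

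$$Y_1=(\mu,\ L,\ V+1_{\{\mu=0\}}L(A,B)),\qquad Y_2=(\mu,V,Z),$$

with $Z=S$ on inactive letters. Active letters are defined as follows.

- **Channel I.** Here $M=m$. The cognitive input also contains $B$. We set $A=S$ and $Z=B$. For this channel put $\ell=\infty$.
- **Channel II.** Here $M=m+3\ell$ for an integer $\ell\ge1$, and $S=(S',S'')$ with $S'\in\mathbb F_2^m$. The cognitive input also contains $A$, $B$ and $B''\in\mathbb F_2^{3\ell}$. We set $Z=(B,B'')$ if $A=S'$, and $Z=0$ otherwise.

These channels belong to Classes I and II respectively.

**Theorem 1.** *Let $K\ge M2^{M+2}$ and $e_0=M2^M/K+2^{-\ell}$. For both channels,*

$$\Psi(h^+)\le C\le\Psi(h^--e_0),\qquad \Psi(h)=M+2d+2\log(K-1+2^{-h}).$$

*Proof:*

*Achievability:* Fix a permutation $\Pi$ on $N$ letters with $\Phi(A,\Pi A)=Nh$, and let $q=2^{-h}/(K-1+2^{-h})$. The primary user sends its message uncoded, so $R_2=M$.

Part of $W_1$ selects a mode sequence with a fixed number of active letters. This number is a multiple of $N$ and equals $qn+O(1)$. Both receivers see the mode sequence. The cognitive encoder splits the active letters into consecutive groups of $N$ and sets $B=\Pi A$ on each group. In Channel II it takes $A=S'$ and $B''=S''$. Receiver 2 inverts $\Pi$ and recovers $S$.

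The rest of $W_1$ is sent through $V$. An inactive letter carries $d$ bits. The active groups form a memoryless additive-noise channel of capacity $N(d-h)$ per group. Hence

$$R_1=h_2(q)+(1-q)\log(K-1)+d-qh=d+\log(K-1+2^{-h})$$

is achievable.

*Converse:* All variables are now sequences of length $n$. Let $T$ be the set of active letters, $O$ the probe outputs on $T$, and $U=(W_1,\mu,V)$. Put

$$\delta_1=H(\mu|W_1),\quad \delta_2=H(V|W_1,\mu),\quad \delta_3=\Delta(Z|U).$$

Then $H(Y_2|W_1)=\delta_1+\delta_2+nM-\delta_3$. Let $Y'$ be the last component of $Y_1$. It reveals $V_i$ whenever $L_i=0$, so by (1)

$$H(Y'|W_1,\mu,L)=I(V;Y'|W_1,\mu,L)+H(O|U,L)\ge\tfrac34\delta_2+H(O|U,L).$$

Also $I(W_1;Y_1)\le H(\mu)-\delta_1+nd-H(Y'|W_1,\mu,L)$. Fano's inequality gives

$$\begin{aligned}n(2R_1+R_2)-o(n)&\le2I(W_1;Y_1)+H(Y_2|W_1)\\&\le n(M+2d)+2H(\mu)-\delta_1-\tfrac12\delta_2-\delta_3-2H(O|U,L).\end{aligned}\tag{3}$$

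The definition of $h^-$, applied for each value of $U$, gives

$$H(O|U,L)\ge h^-\mathrm E|T|-\tfrac18\big[\Delta(A_T|U)+\Delta(B_T|U)\big].\tag{4}$$

We first show that $S_T$ is nearly uniform, although receiver 2 does not observe it. Let $h=h^--e_0\ge-1$. Let $\nu$ give mode $0$ probability $q=2^{-h}/(K-1+2^{-h})\le2/K$, and the other modes equal probabilities. Put $\delta_4=D(P_\mu\|\nu^n)$. Then

$$H(\mu)-h\mathrm E|T|=n\log(K-1+2^{-h})-\delta_4.\tag{5}$$

Let $P_i$ be the conditional law of $S_i$ given $S^{i-1}$, and let $\lambda_i=2^MP_i(S_i)$. By the chain rule,

$$\Delta(S_T|U)\le \mathrm E\sum_{i\in T}\log\big(2^MP(S_i|S^{i-1},U)\big)\le I(S;U)+\mathrm E\sum_{i\in T}\log\lambda_i .$$

The second step holds because, given $U$, the omitted terms of the chain rule for $I(S;U)$ are nonnegative. Apply (2) to the law of $\mu$ given $S$, with reference $\nu^n$:

$$\mathrm E\sum_{i\in T}\log\lambda_i\le\delta_4+I(S;\mu)+q\log e\sum_i\mathrm E[\lambda_i-1].$$

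We have $\mathrm E[\lambda_i-1]=2^M\mathrm E\|P_i-\mathrm{unif}\|_2^2$. By Pinsker's inequality, the last term above is therefore at most $2^{M+1}q\Delta(S)$.

Since $S$ is independent of $W_1$, we have $I(S;U)\le\delta_1+\delta_2$ and $I(S;\mu)\le\delta_1$. Since $Z=S$ outside $T$, we have $\Delta(S)\le\delta_3+M\mathrm E|T|$. Therefore

$$\Delta(S_T|U)\le2\delta_1+\delta_2+\delta_3+\delta_4+(4M2^M/K)\,\mathrm E|T|.\tag{6}$$

Next we claim that

$$\Delta(A_T|U)+\Delta(B_T|U)\le\Delta(S_T|U)+2\delta_3+2^{3-\ell}\mathrm E|T|.\tag{7}$$

For Channel I this is immediate, as $A_T=S_T$ and $B_T=Z_T$. For Channel II, let $\Xi=\{i\in T:A_i\ne S_i'\}$. The vector $S'_T$ is determined by $(A_T,\Xi,S'_\Xi)$, and $Z_T$ is determined by $(B_T,B''_T,\Xi)$. So the left side of (7) is at most

$$\Delta(S_T|U)+\delta_3+2H(\Xi|U)+m\mathrm E|\Xi|.$$

Comparison with the law proportional to $2^{-\ell|\Xi|}$ gives $H(\Xi|U)\le\ell\,\mathrm E|\Xi|+2^{1-\ell}\mathrm E|T|$. Since $Z$ vanishes on $\Xi$, applying (2) to the number of zero letters of $Z_T$, with uniform reference, gives

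$$(2\ell+m)\mathrm E|\Xi|\le\delta_3+2^{1-\ell}\mathrm E|T|.$$

This proves (7).

By (4), (6) and (7),

$$2H(O|U,L)\ge2h\mathrm E|T|-\tfrac14(2\delta_1+\delta_2+3\delta_3+\delta_4).$$

Substitute this into (3) and use (5). Every $\delta_j$ has a negative coefficient, so $2R_1+R_2\le\Psi(h)$. ∎

## IV. MINIMUM OUTPUT ENTROPY OF A PROBE

### A. Rigidity of optimal couplings

Suppose $B$ is a permuted copy of a uniform $A\in\mathbb F_2^n$, and each bit of both vectors is revealed independently with probability $p$. The revealed bits then have entropy $(2p-p^2)n$. The next lemma is a converse. In this section, entropies of revealed bits are always conditioned on their positions.

**Lemma 1.** *Fix $p\in(0,1)$ and $\zeta>0$. There is $\delta>0$ such that the following holds for every $n$. Let $A,B\in\mathbb F_2^n$ satisfy $\Delta(A),\Delta(B),H(B|A)\le\delta n$, and let the revealed bits have entropy at most $(2p-p^2+\delta)n$. Then there is a random variable $U$ with $I(U;A,B)\le\zeta n$ that determines a permutation $\sigma$ and a vector $c$ such that*

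$$\mathrm E\,|\{j:B_j\ne A_{\sigma(j)}+c_j\}|\le\zeta n.$$

*Proof:* Here $o(n)$ means $n$ times a quantity that vanishes as $\delta\to0$, uniformly in $n$, with the other parameters fixed.

*Step 1: all revealing rates.* Reveal the bits of $A$ with probability $a$ and those of $B$ with probability $b$. By submodularity, the resulting entropy is concave in $a$ and in $b$. It therefore dominates its bilinear interpolation from the corners of $[0,1]^2$, which equals $(a+b-ab)n+o(n)$. The difference is $o(n)$ at $(p,p)$. A nonnegative concave function on $[0,1]$ never exceeds its value at $p$ divided by $\min\{p,1-p\}$. So the difference is $o(n)$ everywhere.

Now reveal bits by independent unit-rate Poisson clocks, run for time $s$ on $A$ and time $t$ on $B$. The revealed entropy is

$$F(s,t)=n(1-e^{-s-t})+o(n).$$

By concavity in each variable, the first derivatives obey the same approximation on compact subsets of $(0,\infty)^2$.

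*Step 2: pinning.* For bits $v,v'$, let $H_v$ and $I_{vv'}$ denote entropy and mutual information under the conditional law given the revealed values. Thus $I_{vv}=H_v$. Revealing $v'$ lowers $H_v$ by $I_{vv'}$ on average, so

$$\partial_sF=\mathrm E\sum_{v\in A}H_v,\quad-\partial_s^2F=\mathrm E\sum_{v,v'\in A}I_{vv'},\quad-\partial_s\partial_tF=\mathrm E\sum_{v\in A,\,v'\in B}I_{vv'}.$$

Choose $(s,t)$ uniformly in $[\eta,2\eta]^2$. Let $U$ consist of $(s,t)$ and the revealed bits with their positions. Then $I(U;A,B)\le4\eta n$, and Step 1 gives

$$\mathrm E\sum_{v\in A}(1-H_v)\le4\eta n+o(n),\tag{8a}$$
$$\mathrm E\sum_{v\ne v'\in A}I_{vv'}=o(n),\tag{8b}$$
$$\mathrm E\sum_{v\in A,\,v'\in B}I_{vv'}\ge(1-4\eta)n-o(n).\tag{8c}$$

Bound (8a) holds at each point of the square, while (8b) and (8c) are averages over it. Both (8a) and (8b) also hold for $B$.

*Step 3: frozen bits.* Call $v$ *frozen* if $H_v\le\gamma$, where $0<\gamma\le1/2$. Fix $s$ and $v\in A$. As $t$ grows, $H_v+\int\sum_{v'\in B}I_{vv'}\,dt$ is a martingale. Stop at the first $t\in[\eta,2\eta]$ at which $v$ is frozen.

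The expected integral from that time until $2\eta$ is at most $\gamma$ times the probability of stopping. This probability is at most $2\mathrm E[1-H_v]$, evaluated at $t=2\eta$. Sum over $v$, use (8a), and divide by $\eta$. The frozen bits of $A$ contribute at most $8\gamma n+o(n)$ to (8c). The same holds for $B$.

*Step 4: biased bits.* For unfrozen bits let $\rho_{vv'}$ be the conditional correlation coefficient. Pinsker's inequality gives $\rho_{vv'}^2\le c_\gamma I_{vv'}$ for a constant $c_\gamma$. The $\chi^2$ bound gives $I_{vv'}\le2\rho_{vv'}^2$.

Let $e_A$ be the sum of $\rho_{vv'}^2$ over ordered pairs of distinct unfrozen bits of $A$, and define $e_B$ likewise. By (8b), both have mean $o(n)$. For sets $\mathcal I\subset A$ and $\mathcal J\subset B$ of unfrozen bits,

$$\sum_{v\in\mathcal I,\,v'\in\mathcal J}\rho_{vv'}^2\le\sqrt{(|\mathcal I|+e_A)(|\mathcal J|+e_B)}.\tag{9}$$

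To see this, regard the standardized bits as unit vectors in $L^2$. Then (9) is the Cauchy–Schwarz inequality for the Hilbert–Schmidt inner product of $\sum_{\mathcal I}v\otimes v$ and $\sum_{\mathcal J}v'\otimes v'$.

Call $v$ *balanced* if $1-H_v\le\beta$, where $0<\beta<1/2$. By (8a), each side has on average at most $4\eta n/\beta+o(n)$ unbalanced bits. By (9), unfrozen pairs containing an unbalanced bit contribute at most $8\sqrt{\eta/\beta}\,n+o(n)$ to (8c).

*Step 5: balanced bits.* For two uniform bits with correlation $\rho$, we have $I=\rho^2\psi(|\rho|)$, where

$$\psi(\rho)=\frac{1-h_2((1-\rho)/2)}{\rho^2}=\frac{\log e}2\sum_{k\ge1}\frac{\rho^{2k-2}}{k(2k-1)}.$$

This function increases strictly to $\psi(1)=1$.

For general standardized bits $\hat x,\hat y$, the ratio $I/\rho^2$ is the mean of $(\hat x\hat y)^2\varphi(\rho\hat x\hat y)$ under the product of the marginals. Here $\varphi(u)=((1+u)\log(1+u)-u\log e)/u^2$ is continuous on $[-1,\infty)$. So balanced bits satisfy $I\le\rho^2(\psi(|\rho|)+e_\beta)$, where $e_\beta\to0$ as $\beta\to0$.

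Fix a small $\xi>0$. Call a balanced pair in $A\times B$ *strong* if $|\rho|>1-\xi$. Let $S_1$ and $S_0$ be the expected sums of $\rho^2$ over the strong pairs and over the other balanced pairs. By (9), $S_0+S_1\le n+o(n)$. By (8c) and Steps 3 and 4,

$$S_1+\psi(1-\xi)S_0\ge(1-\kappa)n-o(n),\qquad\kappa=4\eta+16\gamma+8\sqrt{\eta/\beta}+e_\beta.$$

Choose $\beta\le\xi$ and $\gamma$, and then $\eta$, so that $\kappa\le\xi(1-\psi(1-\xi))$. Then $S_1\ge(1-2\xi)n-o(n)$.

By (9), the set $\mathcal J$ of bits of $B$ that lie in a strong pair has expected size $(1-O(\xi))n$. Choose a strong partner for each of them, and let $\mathcal I$ be the set of chosen partners. The left side of (9) is at least $(1-\xi)^2|\mathcal J|$, so $\mathcal I$ also has expected size $(1-O(\xi))n$.

Keep one pair for each element of $\mathcal I$, and extend this matching to a permutation. The bits of a strong pair agree, up to an offset determined by $U$, with probability $1-O(\xi)$. Taking $\xi$, and then $\delta$, small enough completes the proof. ∎

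### B. A probe that tests permutations

A *system* $\mathcal S$ has $G$ *gadgets* and a finite nonempty set $\mathcal T$ of *tests*. An *assignment* $\sigma$ on $n$ points gives each gadget $g$ two permutations $\sigma_{g,1},\sigma_{g,2}$ of $[n]$, called its *arms*. Each test $t$ has a rational weight $w_t$, of either sign, and a set $J_t$ of at least two gadgets. For $t\ne t'$ we require $J_t\not\subseteq J_{t'}$. There are two kinds of test.

- A test of the *first kind* specifies $r(t)\in\{1,2\}$. It holds at $i$ if $\sigma_{g,r(t)}(i)$ is the same for all $g\in J_t$.
- A test of the *second kind* holds at $i$ if $\sigma_{g,2}\sigma_{g,1}^{-1}(i)$ is the same for all $g\in J_t$. For it we set $r(t)=2$.

Let $\mathrm{val}(\sigma)=\sum_tw_t\Pr_i[t\text{ holds at }i]$, with $i$ uniform. Let $\mathrm{val}(\mathcal S)$ be the supremum over all $n$ and $\sigma$.

We now define a probe with $m=2G$ and positive rational parameters $\varepsilon,\theta,\tau$. Index the bits of a letter by $k=2g-2+r$, also written $(g,r)$. Put $z_g=B_{g,1}+B_{g,2}$. At each letter the probe makes the following independent observations.

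1) *Basic observations.* Each of $A_k$ and $B_k$ is revealed with odds $\varepsilon4^{-k}$, and each $z_g$ with odds $\varepsilon4^{-m}/(6G)$, all independently. Odds $o$ mean probability $o/(1+o)$.

2) *Marked observations.* Independently for $r=1,2$, draw $\omega\in\{0,1\}^G$ and reveal $A_{g,r}$ when $\omega_g=1$. Relative to i.i.d. Bernoulli$(\varepsilon^3)$ bits, $\omega$ has density

$$1+\theta\sum_{t:\,r(t)=r}b_t\prod_{g\in J_t}(\omega_g-\varepsilon^3).\tag{10}$$

The rationals $b_t$ are specified below. Each $\omega_g$ has mean $\varepsilon^3$, because $|J_t|\ge2$.

3) *Test observation.* With probability $\tau$, pick $t\in\mathcal T$ uniformly and reveal $\sum_{g\in J_t}u_{t,g}$. Here $u_{t,g}=B_{g,r(t)}$ for the first kind, and $u_{t,g}=A_{g,1}$ for the second.

Unrevealed coordinates are set to zero, so this is a random linear map with $d=7G+1$. The parameters are *admissible* if $\varepsilon,\tau<1$, (10) is nonnegative, and $\Pr[L\neq0]\le1/4$. Admissibility is decidable and holds for small parameters.

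**Theorem 2.** *There are rationals $h_0,f_0$, computable from $\mathcal S$ and $\varepsilon$, such that for all admissible parameters*

$$h^+\le h_0+\tau\big(f_0-\theta\,\mathrm{val}(\mathcal S)\big).\tag{11}$$

*If $\varepsilon$ is small enough, then for every admissible $\theta$, every $\zeta>0$ and all sufficiently small $\tau$,*

$$h^-\ge h_0+\tau\big(f_0-\theta\,\mathrm{val}(\mathcal S)-\zeta\big).\tag{12}$$

*Proof:* From now on $A_k,B_k,z_g$ denote vectors of length $n$. Let $Y$ collect the basic and marked observations, and let $Y^\tau$ collect the test observations.

*Achievability:* Given $\sigma$, take $A$ uniform and $B_{g,r}(j)=A_{g,r}(\sigma_{g,r}(j))$. The bits split into independent two-bit *components* $(g,j)$. Component $(g,j)$ is observed through $B_{g,1},B_{g,2},z_g$ at letter $j$, and through $A_{g,r}$ at letter $\sigma_{g,r}(j)$.

The seven indicators that govern a component are independent, and their law does not depend on $\sigma$. Hence $H(Y)=nh_0$, where $h_0$ is the sum over $g$ of the expected revealed rank of one component. Given $Y$, the components remain independent.

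Consider test $t$ at letter $i$. Let $k_g$ indicate that $u_{t,g}(i)$ is determined by $Y$. Given $Y$, the test output has entropy $1-\prod_{g\in J_t}k_g$. To compute $\mathrm E\prod_gk_g$, expand the product of the densities (10) over all letters and both values of $r$.

A nonconstant term survives only if $\prod_gk_g$ depends on every indicator in that term. For a factor coming from a test $t'$, this forces $J_{t'}\subseteq J_t$, and so $t'=t$. It also forces the marked indicators of arm $r(t)$ of all these components to lie at one letter. This happens exactly when $t$ holds at $i$. Writing $\mathrm E_0$ for expectation with $\theta=0$, we obtain

$$\mathrm E\prod_{g\in J_t}k_g=\prod_{g\in J_t}\mathrm E_0k_g+\theta b_t\iota_t\,1_{\{t\text{ holds at }i\}},\qquad\iota_t=\prod_{g\in J_t}\mathrm E_0[(\omega_g-\varepsilon^3)k_g].$$

Each $k_g$ is increasing in $\omega_g$, and $\omega_g$ is decisive with positive probability. For the first kind, it is decisive when nothing else in the component is revealed. For the second kind, it is decisive when only $z_g$ is revealed. So $\iota_t>0$.

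Set $b_t=|\mathcal T|w_t/\iota_t$, and let $f_0$ be the average over $t$ of $1-\prod_g\mathrm E_0k_g$. Averaged over $t$ and $i$, the entropy of a test output given $Y$ is then

$$f_0-\theta\,\mathrm{val}(\sigma)\in[0,1].\tag{13}$$

Subadditivity of entropy gives (11).

A letter shares a component with at most $6G$ other letters. Count only the tested letters that share no component with another tested letter. Their outputs are independent given $Y$, so for any test probability $\tau'$,

$$H(Y,Y^{\tau'})\ge nh_0+n\tau'(1-6G\tau')\big(f_0-\theta\,\mathrm{val}(\sigma)\big).\tag{14}$$

*Converse:* Let $(A,B)$ be arbitrary. Put

$$\Delta=\Delta(A)+\Delta(B),\qquad x_k=n-I(A_k;B_k),\qquad x=\sum_kx_k.$$

*Step 1: an exact lower bound.* Apply (1) in turn to each basic observation and to each of the two marked observations. Each application replaces letterwise revealing by revealing the whole vector with the same probability. For a marked observation, that vector is $(A_{g,r})_{g\in[G]}$. The result is

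$$H(Y)\ge H_{\rm blk}:=\mathrm E_\Omega H(X_\Omega),$$

where $X_\Omega$ is the resulting random subfamily of the vectors $A_k,B_k,z_g$.

Let $\mathrm{rk}(\Omega)$ be the rank of the corresponding linear forms when each $A_k$ is identified with $B_k$. Rank is additive over gadgets, so $\mathrm E\,\mathrm{rk}(\Omega)=h_0$. Put $e(\Omega)=H(X_\Omega)-n\,\mathrm{rk}(\Omega)$.

If $\Omega$ involves only $A$ or only $B$, then $e(\Omega)\ge-\Delta$. In general, replacing $A_k$ by $B_k$ costs at most $H(B_k|A_k)\le x_k$, so $e(\Omega)\ge-\Delta-x$. For mixed pairs we have the sharper bounds

$$e(\{A_k,B_k\})\ge x_k-\Delta,$$
$$e(\{A_k,B_{k'}\}),\ \ e(\{A_{k'},B_k\}),\ \ e(\{A_k,z_g\})\ \ge\ -x_k-2\Delta\qquad(k'\ne k).$$

The first is immediate. For the others, let $b$ be $B_{k'}$ or $z_g$. Then

$$I(A_k;b)+I(A_k;B_k)\le H(A_k)+I(b;B_k)\le n+\Delta,$$

so $I(A_k;b)\le x_k+\Delta$. The bound on $I(A_{k'};B_k)$ is symmetric.

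Charge each pair with two different indices to the smaller index. Let $P_\emptyset$ be the probability that nothing is revealed. The mixed pairs then give $x_k$ a total coefficient of at least

$$P_\emptyset\,\varepsilon^216^{-k}\big(1-\tfrac23-\tfrac16\big).$$

The probability of three or more basic observations, or of any marked one, is $O(\varepsilon^3)$. The probability that $\Omega\ne\emptyset$ is $O(\varepsilon)$. The implied constants depend only on $G$. So for small $\varepsilon$ there is $c>0$ with $H_{\rm blk}\ge nh_0+cx-\Delta/16$. Consequently,

$$\mathcal E:=H(Y)+\Delta/8-nh_0\ \ge\ \big(H(Y)-H_{\rm blk}\big)+cx+\Delta/16.\tag{15}$$

All three terms on the right are nonnegative.

*Step 2: near equality.* We have

$$\Phi(A,B)+\Delta/8=nh_0+\mathcal E+H(Y^\tau|Y).$$

If $\mathcal E\ge\tau n$, the bound required for (12) follows from (13). So assume $\mathcal E<\tau n$. Let $o(n)$ now refer to $\tau\to0$, uniformly in $n$ and in the law of $(A,B)$. By (15), the quantities $\Delta$, $x$ and $H(Y)-H_{\rm blk}$ are all $o(n)$.

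Fix $k$. In Step 1, treat the basic observations of $A_k$ and $B_k$ last. With a fixed positive probability, none of the other observations is made. On that event, the last two applications of (1) can lose only $o(n)$. Hence the basic observations of $(A_k,B_k)$ alone, made with probability $p$, have entropy at most $(2p-p^2)n+o(n)$.

Apply Lemma 1 to every $k$, with independent randomization. We obtain $U$ with $I(U;A,B)=o(n)$. It determines an assignment $\sigma$ and offsets $c_k$ such that the vector

$$\tilde B_k(j)=A_k(\sigma_k(j))+c_k(j)$$

differs from $B$ in $o(n)$ positions on average. In particular, $H(B+\tilde B)=o(n)$ and $\Delta(A|U)=o(n)$.

*Step 3: the tests.* Fix $\tau'\in(0,1)$ with $6G\tau'\le\min\{\zeta/2,1\}$. Replacing $B$ by $\tilde B$ changes the entropy of the observations, given $U$, by at most $H(B+\tilde B)$. Given $U$, the new observations are an affine function of $A$. Their entropy is therefore at least their expected rank minus $\Delta(A|U)$. That rank is bounded below by (14). Since $H(Y)\le nh_0+\mathcal E$, we get

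$$H(Y^{\tau'}|Y)\ge n\tau'\big(f_0-\theta\,\mathrm{val}(\mathcal S)-\zeta/2\big)-o(n).$$

Finally, for $\tau\le\tau'$, inequality (1) gives $H(Y^\tau|Y)\ge(\tau/\tau')H(Y^{\tau'}|Y)$. This proves (12) for small $\tau$. ∎

## V. UNCOMPUTABILITY OF THE CAPACITY REGION

**Lemma 2.** *From a subgroup test with sofic value $v^*$ and a positive integer $\Lambda$, one can compute a system $\mathcal S_\Lambda$ and a rational $a_\Lambda$ such that $\mathrm{val}(\mathcal S_\Lambda)\ge v^*+a_\Lambda$. Equality holds for all large $\Lambda$.*

*Proof:* By inclusion–exclusion, the value of an action $\phi$ has the form

$$c_\emptyset+\sum_Qc_Q\Pr_x[\phi(w)x=x\text{ for all }w\in Q].$$

The coefficients are computable rationals. The sum runs over finitely many nonempty sets $Q$ of non-identity words.

Let $\mathcal W$ be a finite set of reduced words containing the identity $1$, the generators, and every $Q$. Take it closed under deletion of the first letter. For each $w\in\mathcal W$, create a gadget $[w]$ with arms $\sigma_w,\sigma'_w$. Add the following *consistency tests*, each of weight $\Lambda$.

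1) For $w\ne1$, test $\sigma'_w\sigma_w^{-1}=\sigma'_1\sigma_1^{-1}$.
2) For each relation $u=av$ with $u,v\in\mathcal W$ and $a\in\Sigma$, create new gadgets $g,g'$. Use five tests:
$$\sigma_{g,1}=\sigma_v,\quad\sigma_{g,2}=\sigma'_u,\quad\sigma_{g',1}=\sigma_1,\quad\sigma_{g',2}=\sigma'_a,\quad\sigma_{g,2}\sigma_{g,1}^{-1}=\sigma_{g',2}\sigma_{g',1}^{-1}.$$
3) For each $Q$, create a new gadget $g_Q$ and test $\sigma_{g_Q,1}=\sigma_1$.

For each $Q$, also add a *scoring test* of weight $c_Q$. It checks that the first arms of $g_Q$ and of all $[w]$ with $w\in Q$ agree. No gadget set of a test contains another, so this is a system. Let $N$ be the number of consistency tests, and put $a_\Lambda=\Lambda N-c_\emptyset$.

Given an action $\phi$, set $\sigma_w=\sigma'_w=\phi(w)$ and define the other arms by the tests. All consistency tests hold everywhere, and the value of the assignment is that of $\phi$ plus $a_\Lambda$.

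Conversely, take any assignment, and let $\delta$ be the sum of the failure probabilities of its consistency tests. Write $\approx$ for agreement outside an $O(\delta)$ fraction of points, with constants independent of $\Lambda$. Hamming distance is invariant under multiplication on either side. So 1) and 2) give

$$\sigma_u\sigma_v^{-1}\approx\sigma_a\sigma_1^{-1}\qquad\text{whenever }u=av.$$

Define an action by $\phi(a)=\sigma_1^{-1}\sigma_a$. Induction on word length gives $\sigma_w\approx\sigma_1\phi(w)$ for all $w\in\mathcal W$. By 3), the scoring tests contribute at most $v^*-c_\emptyset+O(\delta)$. The consistency tests contribute $\Lambda(N-\delta)$. For large $\Lambda$, the total is at most $v^*+a_\Lambda$. ∎

**Theorem 3.** *Fix either Class I or Class II, and any constant $\Gamma>0$. No algorithm, given a channel in that class, outputs a number within $\Gamma$ bits of $C$. In particular, no algorithm approximates the capacity region of the C-IFC with a deterministic primary output to within any fixed number of bits.*

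*Proof:* Suppose such an algorithm exists. Both classes are closed under products, and the $k$-fold product of a channel has weighted sum capacity $kC$. So $C$ can be computed to any accuracy.

Take a subgroup test with sofic value $v^*$. Enumerate all $\Lambda$, all admissible $(\varepsilon,\theta,\tau)$ for $\mathcal S_\Lambda$, and all $(\ell,K)$ allowed in Th. 1. Each choice gives a rational channel in the class. Define $v$ by

$$C=\Psi\big(h_0+\tau(f_0-\theta v)\big).$$

The function $\Psi$ is strictly decreasing, and $C$ lies in its range by Th. 1. So $v$ can be computed to any accuracy.

By Th. 1, (11) and Lemma 2, every choice satisfies $v-a_\Lambda\ge v^*$.

Now take $\Lambda$ large enough for equality in Lemma 2, and $\varepsilon$ small enough for (12). Fix an admissible $\theta$ and any $\zeta>0$. For small $\tau$, Th. 1 and (12) give

$$v-a_\Lambda\le v^*+(\zeta+e_0/\tau)/\theta .$$

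We can make $e_0$ arbitrarily small by increasing $\ell$ and then $K$. Hence the infimum of $v-a_\Lambda$ over the enumeration is $v^*$.

We thus obtain computable upper bounds converging to $v^*$. Enumerating finite actions gives lower bounds converging to $v^*$. Running both procedures computes $v^*$ to any accuracy, contradicting the Fact.

Finally, an approximation of the region gives an approximation of $C$, which proves the last claim. ∎

**Remark 1.** *Consider any formula built from finitely many maxima and minima of combinations of mutual informations, with a number of letters and auxiliary alphabet sizes computable from the channel. A grid search evaluates it to any accuracy. By Th. 3, no such formula gives the capacity of either class. The region of [3, Th. 1] is of this form, by the support lemma. Computability therefore depends on which receiver is noiseless.*

**Remark 2.** *The scheme of Th. 1 operates at $R_2=\log|\mathcal X_2|$, the rate the primary user would have on a clean link. The same proof shows that the largest cognitive rate that preserves this primary rate is uncomputable. In Channel I, receiver 2 also recovers $W_1$. So Th. 3 holds as well when the primary receiver must decode both messages.*

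**Remark 3.** *For the Gaussian channel, [3] proves both an additive gap and a multiplicative gap of two. The multiplicative gap extends to every discrete memoryless C-IFC, by time-sharing between the two computable single-user capacities. Th. 3 shows that no computable additive gap extends, even to semi-deterministic channels.*

## VI. CONCLUSIONS

We showed that the semi-deterministic C-IFC with a noiseless primary receiver has an uncomputable capacity region. This holds in strong interference and for one-sided channels. Together with [3], it resolves both semi-deterministic cases, in opposite ways. The difficulty comes from the cognitive transmitter's freedom to re-route primary symbols. Re-routing costs the primary user nothing, but it changes the entropy of the interference at the cognitive receiver.

Our channels need unbounded alphabets, so the theorem does not decide the scalar Gaussian C-IFC in strong interference. It also does not exclude expressions whose auxiliary alphabets have no computable bound, although no algorithm could evaluate such an expression.
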